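# Poincaré recurrence and the dimension of hyperbolic measures: a proof of the Barreira–Saussol conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every ergodic hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism, a typical point first returns to its $r$-neighbourhood at time $r^{-\dim_H\mu+o(1)}$. This was conjectured by Barreira and Saussol in 2001. No mixing, Gibbs or conformality assumption is needed. We estimate all successive returns uniformly, and we also treat non-invertible maps, $C^1$ diffeomorphisms with domination, and flows. For measures with zero exponents we obtain sharp bounds.

## 1. Introduction

Let $f$ be a Lipschitz map of a closed Riemannian manifold $M$, and let $\mu$ be an ergodic invariant probability measure with entropy $h$. Let $\tau_r^j(x)$ be the $j$-th smallest integer $k\ge1$ with $d(f^kx,x)<r$, and put $\tau_r=\tau_r^1$. The *recurrence rates* $\underline R,\overline R$ and the *pointwise dimensions* $\underline d_\mu,\overline d_\mu$ are the lower and upper limits, as $r\to0$, of
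$$\frac{\log\tau_r(x)}{-\log r}\qquad\text{and}\qquad\frac{\log\mu(B(x,r))}{\log r}$$
respectively. When $f$ is differentiable, $\mu$ is *hyperbolic* if none of its Lyapunov exponents is zero.

Following Boshernitzan [Bo] and Ornstein–Weiss [OW], Barreira and Saussol [BS] proved that
$$\underline R\le\underline d_\mu,\qquad \overline R\le\overline d_\mu\qquad\text{a.e.}\tag{1}$$
They made the following conjecture, which is restated in [V, §1].

**Conjecture.** If $f$ is a $C^{1+\alpha}$ diffeomorphism and $\mu$ is ergodic and hyperbolic, then $\underline R=\overline R=\dim_H\mu$ almost everywhere.

### Previous results

Equality in (1) was known in the following cases:

* Equilibrium states of Hölder potentials on locally maximal hyperbolic sets (Barreira–Saussol [BS]).
* Positive entropy measures of sufficiently regular piecewise monotone interval maps (Saussol–Troubetzkoy–Vaienti [STV]).
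* Lipschitz systems with positive entropy and superpolynomial decay of correlations, and hyperbolic measures of zero entropy (Saussol [S]).

For measures with only positive exponents, Varandas [V] gave the bounds $h/\lambda_{\max}\le\underline R\le\overline R\le h/\lambda_{\min}$. For flows, Rousseau [R] treated suspensions over rapidly mixing systems, and Galatolo–Pacifico [GP] treated the physical measure of geometric Lorenz flows.

To my knowledge, the earlier equalities in positive entropy all require either conformality or a quantitative mixing or Gibbs property. They do not cover arbitrary ergodic measures even for Anosov diffeomorphisms.

### New results

**Theorem A.** Let $\mu$ be ergodic and hyperbolic. Assume one of the following.

(a) $f$ is a $C^{1+\alpha}$ map. It need not be invertible, and critical points and the exponent $-\infty$ are allowed.

(b) $f$ is a $C^1$ diffeomorphism with a dominated splitting $E\oplus F$ over $\operatorname{supp}\mu$, and the exponents are negative on $E$ and positive on $F$.

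Then, for almost every $x$,
$$\tau_r^j(x)=\frac{j}{\mu(B(x,r))}\;r^{o(1)}\qquad\text{as }r\to0,\text{ uniformly in }j\ge1 .$$
In particular, $\underline R=\underline d_\mu$ and $\overline R=\overline d_\mu$ almost everywhere.

Ergodic hyperbolic measures of $C^{1+\alpha}$ diffeomorphisms satisfy $\underline d_\mu=\overline d_\mu=\dim_H\mu$ a.e. [BPS]. This gives:

**Corollary.** The Barreira–Saussol conjecture holds.

Next, let $\delta^s,\delta^u$ be the Ledrappier–Young dimensions of $\mu$ along stable and unstable manifolds, and let $E^c$ be the Oseledets space of exponent zero.

**Theorem B.** For every ergodic measure of a $C^2$ diffeomorphism,
$$\delta^s+\delta^u\le\underline R\le\overline R\le\delta^s+\delta^u+\dim E^c\qquad\text{a.e.}$$

The upper bound follows from (1) and [LY]. The lower bound is new. By (1), it strengthens the inequality $\underline d_\mu\ge\delta^s+\delta^u$ of Ben Ovadia and Rodriguez Hertz [BR]. Both bounds are sharp (§7).

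**Theorem C.** Let $\mu$ be ergodic for a $C^2$ flow $\varphi$ on $M$, which may have singularities. Suppose that $\mu$ is not carried by a fixed point or a periodic orbit, and that zero is a simple exponent. Define the recurrence rates using $\tau_r(x)=\inf\{t\ge1:d(\varphi_tx,x)<r\}$. Then $\underline R=\overline R=\dim_H\mu-1$ almost everywhere.

### Method

The starting point is the idea by which Oliveira and Tian [OT] proved non-uniform specification. Visits to a Pesin block are nonlacunary. A time window can therefore be adjusted, at sublinear cost, to the visit times, where exponential shadowing estimates are uniform. They applied this to the return time of a ball *as a set*, a different quantity, of order $|\log r|$.

We use the idea to show that the itinerary after time $O(|\log r|)$ determines *every* sufficiently late point of the orbit to precision $r$, including points far outside the block. Entropy theory shows that this distant itinerary says almost nothing about the initial position. These two facts replace decay of correlations.

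Conditioning on a one-sided itinerary is in the spirit of Kontoyiannis's proof [K] of the Ornstein–Weiss theorem. The partition in §2 is Mañé's [M]. The counting in §5 is inspired by [BPS] and [BR].

## 2. Preliminaries

Let $L\ge2$ be a Lipschitz constant of $f$. Let $(\Omega,T,\nu)$ be the natural extension, with projection $\pi:\Omega\to M$. It is invertible and ergodic, and has entropy $h$. For a diffeomorphism, $\Omega=M$. We discard invariant null sets without comment.

For a partition $\mathcal P$, write $\mathcal P_i^j=\bigvee_{k=i}^jT^{-k}\mathcal P$. For a linear map $J$, write $\mathfrak m(J)=\inf_{\|v\|=1}\|Jv\|$. On the zero space, $\|J\|=0$ and $\mathfrak m(J)=\infty$. The letter $C$ denotes constants independent of the scale and of the time parameters.

### The upper bound on return times

Let $\mathcal D_n$ be a Voronoi partition associated with a maximal $e^{-n}/3$-separated set. Its cells have diameter less than $e^{-n}$. Let $D^*$ be the open $5e^{-n}$-neighbourhood of $D\in\mathcal D_n$. These neighbourhoods have bounded overlap, so
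$$\sum_{D\in\mathcal D_n}\mu(D^*)\le C.\tag{2}$$
We ignore cells of measure zero.

**Lemma 1.** For a.e. $x$ and all large $n$, the cell $D=\mathcal D_n(x)$ satisfies
$$\mu(D^*)\le n^2\mu(D),\qquad \tau^j_{e^{-n}}(x)\le\frac{jn^2}{\mu(D)}\quad\text{for all }j\ge1.$$

*Proof.* By (2) and Markov's inequality, the first inequality fails on a set of measure at most $Cn^{-2}$.

The $j$-th return time to $D$ is a Birkhoff sum of the first return time under the induced map. The first return time has integral $1$ over $D$, by Kac's lemma. By the maximal ergodic inequality, the second inequality fails on a subset of $D$ of measure at most $\mu(D)n^{-2}$. Sum over $D$ and apply Borel–Cantelli. ∎

If $e^{-n}\le r\le e^{-n+1}$, then $D\subset B(x,r)\subset D^*$. Hence, for a.e. $x$ and large $n$,
$$\mu(D^*)\le n^2\mu(B(x,r)),\qquad \tau_r^j(x)\le \frac{jn^4}{\mu(B(x,r))}.\tag{3}$$
This proves (1) and the upper bound in Theorem A.

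### Visits and partitions

For $\Lambda\subset\Omega$ of positive measure, let $\dots<t_{-1}<0\le t_0<t_1<\dots$ be the times at which the orbit of $\omega$ visits $\Lambda$.

**Lemma 2** (nonlacunarity; [OT, Proposition 3.1]). For a.e. $\omega$, we have $t_i/i\to1/\nu(\Lambda)$ as $i\to\pm\infty$. Consequently $t_{i+1}-t_i=o(|t_i|)$.

*Proof.* Apply Birkhoff's theorem to $1_\Lambda$, for $T$ and for $T^{-1}$. ∎

For $\omega\in\Lambda$, put $\ell(\omega)=t_1-t_{-1}$. This function is integrable by Kac's lemma. Given $b>0$, define a partition $\mathcal P(\Lambda,b)$ as follows. One atom is $\Omega\setminus\Lambda$. Each set $\{\omega\in\Lambda:\ell(\omega)=l\}$ is divided into at most $Ce^{bl\dim M}$ atoms whose projections have diameter at most $e^{-bl}$.

This partition has finite entropy. Indeed, a positive integer-valued variable of finite mean has finite entropy, and the subdivision adds at most $\log C+b\dim M\int_\Lambda\ell\,d\nu$.

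### Exponential shadowing

Call a set $\Lambda$ of positive measure a *block* if it has the following two properties.

* There are splittings $T_{\pi\omega}M=E_\omega\oplus F_\omega$, for $\omega\in\Lambda$, with uniformly bounded projections.
* The first-return derivative $J=Df^{t_1}(\pi\omega)$ satisfies
$$JE_\omega\subset E_{T^{t_1}\omega},\qquad JF_\omega=F_{T^{t_1}\omega},\qquad \mathfrak m(J|F_\omega)\ge4\max\{1,\|J|E_\omega\|\}.$$

The block is *hyperbolic* if also $\|J|E_\omega\|\le1/4$ for all $\omega\in\Lambda$. On a block, the norm $|v|=\max\{\|v^E\|,\|v^F\|\}$ is uniformly equivalent to the Riemannian norm.

**Lemma 3.** Let $f$ be $C^{1+\alpha}$, let $\Lambda$ be a block, and let $b$ be sufficiently large. Let $\omega\in\Lambda$, and let $(z_j)_{j\in\mathbb Z}$ be an $f$-orbit. Call the index $i$ *close* if
$$d(\pi T^{t_i}\omega,z_{t_i})\le2e^{-b\ell(T^{t_i}\omega)},$$
and in that case put $v_i=\exp_{\pi T^{t_i}\omega}^{-1}z_{t_i}$.

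(i) If $0,\dots,p$ are close, then $\|v_0^F\|\le\max\{\|v_0^E\|,2^{-p}\}$.

(ii) If $\Lambda$ is hyperbolic and $-p,\dots,p$ are close, then $|v_0|\le2^{-p}$.

*Proof.* In exponential coordinates, the one-step Taylor remainder of $f$ is at most $C\|v\|^{1+\alpha}$. Hence there is $b_1$ such that, for $t\ge1$ and $\|v\|\le e^{-b_1t}$,
$$\|\exp_{f^tx}^{-1}f^t(\exp_xv)-Df^tv\|\le\sum_{j=0}^{t-1}L^{t-1-j}\,C(L^j\|v\|)^{1+\alpha}\le e^{b_1t}\|v\|^{1+\alpha}.$$
Since $t_{i+1}-t_i\le\ell(T^{t_i}\omega)$, for large $b$ we have $|v_i|\le1$ at close indices and, at consecutive close indices,
$$v_{i+1}=J_iv_i+w_i,\qquad |w_i|\le|v_i|/4,$$
where $J_i$ is the first-return derivative at $T^{t_i}\omega$.

Suppose that $\|v_i^F\|\ge\|v_i^E\|$, and put $m=\mathfrak m(J_i|F)\ge4$. Then
$$\|v_{i+1}^F\|\ge(m-\tfrac14)|v_i|,\qquad\|v_{i+1}^E\|\le\tfrac{m+1}4|v_i|.$$
So this cone condition persists, and $|v_{i+1}|\ge2|v_i|$. This proves (i).

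In (ii), if the cone condition fails at $i$, then $|v_i|=\|v_i^E\|\le|v_{i-1}|/2$. Thus $|v_i|\le\frac12\max\{|v_{i-1}|,|v_{i+1}|\}$ for every $|i|<p$. Iterating gives (ii). ∎

## 3. Itineraries determine positions

**Proposition 4.** Under the hypotheses of Theorem A, there are a partition $\mathcal P$ of $\Omega$ with finite entropy, a set $\Gamma$ of positive measure, and constants $c>0$ and $n_0$, such that
$$\operatorname{diam}\pi(\mathcal P_{-n}^n(\omega))\le e^{-cn}\qquad(\omega\in\Gamma,\ n\ge n_0).$$

*Proof.* It suffices to prove exponential decay at each point of a set of positive measure. The constants are then uniform on a subset of positive measure.

*Case (a).* If $\Omega$ is finite, use the partition into points. Otherwise $T$ is aperiodic. The semi-invertible Oseledets theorem [FLQ] requires an invertible base but allows singular matrices. It gives a measurable splitting $T_{\pi\omega}M=E_\omega\oplus F_\omega$ with $DfE_\omega\subset E_{T\omega}$ and $DfF_\omega=F_{T\omega}$, such that
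$$\|Df^t|E_\omega\|\to0,\qquad\mathfrak m(Df^t|F_\omega)\to\infty\qquad\text{a.e.}$$

Choose $t_*$ and a set of positive measure on which the projections are bounded and, for all $t\ge t_*$, these two quantities are respectively at most $1/4$ and at least $4$. By aperiodicity, this set has a subset $\Lambda$ of positive measure whose return times are all at least $t_*$. Then $\Lambda$ is a hyperbolic block.

Take $\mathcal P=\mathcal P(\Lambda,b)$ with $b$ large. If $\omega\in\Lambda$ and $\omega'\in\mathcal P_{-n}^n(\omega)$, then every $i$ with $|t_i|\le n$ is close for the orbit $z_j=\pi T^j\omega'$. Lemmas 2 and 3(ii) give
$$\operatorname{diam}\pi(\mathcal P_{-n}^n(\omega))\le C\,2^{-\nu(\Lambda)n/2}$$
for a.e. $\omega\in\Lambda$ and all large $n$.

*Case (b).* Put $g=f^q$. By domination, $\|Dg|E_x\|\le\frac14\mathfrak m(Dg|F_x)$ on $\operatorname{supp}\mu$ for all large $q$. Set
$$\psi^+=\log\mathfrak m(Dg|F),\qquad \psi^-=\log\mathfrak m(Dg^{-1}|E).$$
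As $q\to\infty$, the functions $\psi^\pm/q$ converge in $L^1$ to positive constants. Conditional expectation contracts $L^1$. We may therefore fix $q$ so that, on a set of positive measure, the Birkhoff limits of $\psi^+$ under $g$ and of $\psi^-$ under $g^{-1}$ both exceed $2$. Let $x$ belong to this set.

Take a finite partition $\mathcal P$ of small diameter. For $y\in\mathcal P_{-qp}^{qp}(x)$ and $|i|\le p$, put $v_i=\exp_{g^ix}^{-1}g^iy$. The splitting is continuous and $g^{\pm1}$ is $C^1$. So, if the diameter is small enough, then $|v_i|\le1$ and
$$|v_{i\pm1}-Dg^{\pm1}v_i|\le\tfrac14e^{\min\psi^\pm}|v_i|.$$
If $\|v_0^F\|\ge\|v_0^E\|$, the computation in Lemma 3 shows that this condition persists forwards, with $|v_{i+1}|\ge\frac12e^{\psi^+(g^ix)}|v_i|$. Otherwise the symmetric statement holds backwards. In both cases $|v_0|\le e^{-p}$ for all $p$ exceeding a bound that depends only on $x$. ∎

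The next lemma passes from the good set $\Gamma$ to *all* late times. Nonlacunarity is essential here.

**Lemma 5.** Fix an integer $A>1/c$, and write $N=An$. For a.e. $\omega$ and all large $n$:

(i) $\operatorname{diam}\pi(\mathcal P_{-N}^N(\omega))<e^{-n}$.

(ii) $\operatorname{diam}\pi\big(T^k(\mathcal P_{N+1}^\infty(\omega))\big)<e^{-n}$ for every $k\ge3N$.

*Proof.* (i) Choose $s\ge0$ with $T^{-s}\omega\in\Gamma$. Apply Proposition 4 at time $-s$, with window radius $N-s$. The diameter in (i) is at most $L^se^{-c(N-s)}$, which is less than $e^{-n}$ for large $n$.

(ii) Let $s$ be the last visit to $\Gamma$ not later than $k$. By Lemma 2, $k-s=o(k)$. For large $N$ and every $k\ge3N$, the window of radius $\lceil k/2\rceil$ about $s$ therefore lies in $[N+1,\infty)$. The diameter in (ii) is thus at most
$$L^{k-s}e^{-ck/2}\le e^{-ck/3}\le e^{-cN}<e^{-n}.\qquad∎$$

## 4. Proof of Theorem A

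The following lemma holds for any invertible ergodic system and any partition $\mathcal P$ of finite entropy. Let $h_{\mathcal P}=h_\nu(T,\mathcal P)$, and let $\mathcal F_N$ be the $\sigma$-algebra generated by $\mathcal P_{N+1}^\infty$.

**Lemma 6.** Let $\varepsilon>0$.

(i) For a.e. $\omega$ and all large $N$, we have $\nu(\mathcal P_{-N}^N(\omega))\ge e^{-(2h_{\mathcal P}+\varepsilon/2)N}$.

(ii) There are sets $\Omega_N$ such that a.e. $\omega$ belongs to $\Omega_N$ for all large $N$, and
$$\nu(\Omega_N\cap H\cap Z)\le e^{\varepsilon N}\nu(H)\nu(Z)$$
whenever $H$ is a union of atoms of $\mathcal P_{-N}^N$ and $Z\in\mathcal F_N$.

*Proof.* (i) Apply the Shannon–McMillan–Breiman theorem to $T$ and $T^{-1}$. Eventually both $\mathcal P_0^N(\omega)$ and $\mathcal P_{-N}^0(\omega)$ have measure at least $e^{-(h_{\mathcal P}+\varepsilon/8)N}$. At most $e^{(2h_{\mathcal P}+\varepsilon/4)N}$ atoms of $\mathcal P_{-N}^N$ are intersections of two such sets. Those among them that violate (i) have total measure at most $e^{-\varepsilon N/4}$. Apply Borel–Cantelli.

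(ii) For an atom $Q$ of $\mathcal P_{-N}^N$, put $p_Q=\nu(Q\mid\mathcal F_N)$. Define
$$\Omega_N=\bigcup_Q\big(Q\cap\{p_Q\le e^{\varepsilon N}\nu(Q)\}\big).$$
Since $p_Q$ is $\mathcal F_N$-measurable,
$$\nu(\Omega_N\cap Q\cap Z)=\int_{Z\cap\{p_Q\le e^{\varepsilon N}\nu(Q)\}}p_Q\,d\nu\le e^{\varepsilon N}\nu(Q)\nu(Z).$$
Summing over $Q\subset H$ gives the inequality.

Let $I$ be the conditional information function of $\mathcal P$ given $\mathcal P_1^\infty$. Its integral is $h_{\mathcal P}$. For $Q=\mathcal P_{-N}^N(\omega)$, the chain rule and Birkhoff's theorem give
$$-\log p_Q(\omega)=\sum_{j=-N}^NI(T^j\omega)=2Nh_{\mathcal P}+o(N)\qquad\text{a.e.}$$
Together with (i), this shows that $\omega\in\Omega_N$ for large $N$. ∎

Now take $\mathcal P$ and $N=An$ as in Lemma 5. By (3), only the lower bound on $\tau_r^j$ remains to be proved.

If $h=0$, then $h_{\mathcal P}=0$. Lemmas 5(i) and 6(i) give $\mu(B(x,r))=r^{o(1)}$, so the trivial bound $\tau_r^j\ge j$ suffices.

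Assume that $h>0$, and fix $\varepsilon$ with $0<2\varepsilon<h/\log L$.

**Step 1: late returns.** We claim that, for a.e. $x$, all large $n$ and all $K\ge1$,
$$\#\{k:3N\le k\le K,\ d(f^kx,x)<3e^{-n}\}\le Ke^{2\varepsilon n}\mu(\mathcal D_n(x)^*).\tag{4}$$

For $D\in\mathcal D_n$, define
$$Y_D=\Big\{\omega:\sup_{K\ge1}\frac1K\sum_{k=1}^K1_{D^*}(\pi T^k\omega)>e^{2\varepsilon n}\mu(D^*)\Big\},\qquad Z_D=\{\nu(Y_D\mid\mathcal F_N)=1\}.$$
Then $Z_D\in\mathcal F_N$. The maximal ergodic inequality gives $\nu(Z_D)\le\nu(Y_D)\le e^{-2\varepsilon n}$.

Let $H_D$ be the union of the atoms of $\mathcal P_{-N}^N$ whose projections lie in $D^*$. Then $\nu(H_D)\le\mu(D^*)$. By Lemma 6(ii), applied with $\varepsilon/A$, and by (2),
$$\sum_{D\in\mathcal D_n}\nu(\Omega_N\cap H_D\cap Z_D)\le Ce^{-\varepsilon n}.$$
Hence, for a.e. $\omega$ and large $n$, there is no $D\in\mathcal D_n$ with $\omega\in H_D\cap Z_D$.

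Suppose that (4) fails for $x=\pi\omega$ and a large $n$. Put $D=\mathcal D_n(x)$. Lemma 5(i) gives $\omega\in H_D$. By Lemma 5(ii), every $\omega'\in\mathcal P_{N+1}^\infty(\omega)$ satisfies $\pi T^k\omega'\in D^*$ at every time $k$ counted in (4). Thus the entire atom $\mathcal P_{N+1}^\infty(\omega)$ lies in $Y_D$. For a.e. $\omega$, the conditional measure given $\mathcal F_N$ is carried by this atom, so $\omega\in Z_D$. This contradiction proves (4).

**Step 2: there are no early returns.** The ball $B(x,\rho L^{-m})$ lies in the Bowen ball of length $m$ and radius $\rho$. By the Brin–Katok theorem [BK], the exponential decay rate of the measure of these Bowen balls tends to $h$ as $\rho\to0$. Hence $\underline d_\mu\ge h/\log L$ a.e.

For $K=3A(n+1)$, the right side of (4) therefore tends to zero. It follows that
$$d(f^kx,x)\ge3e^{-\lfloor k/(3A)\rfloor}\qquad\text{for all large }k.$$
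Also, a.e. $x$ is nonperiodic, because $h>0$. Consequently, for large $n$, no $k\in[1,3N)$ satisfies $d(f^kx,x)<3e^{-n}$. So (4) holds with the range $1\le k\le K$.

**Step 3: conclusion.** Let $e^{-n}\le r\le e^{-n+1}$, and take $K=\tau_r^j(x)$. Using (3), we obtain
$$j\le\tau_r^j(x)\,e^{2\varepsilon n}n^2\mu(B(x,r))\qquad\text{for all }j\ge1.$$
Letting $\varepsilon\to0$ along a sequence proves Theorem A. ∎

## 5. The lower bound in the presence of zero exponents

In this section $f$ is a $C^2$ diffeomorphism and $\delta=\delta^s+\delta^u$. To treat Theorems B and C together, let $\varphi$ be a $C^1$ flow commuting with $f$, possibly the trivial flow. Put
$$\Delta_k(x)=\min_{|a|\le1}d(\varphi_af^kx,x).$$

**Proposition 7.** If $\delta>0$, then for a.e. $x$,
$$\limsup_{k\to\infty}\frac{-\log\Delta_k(x)}{\log k}\le\frac1\delta.$$

### Quoted facts

Write $d^u$ and $B^u$ for distances and balls within an unstable manifold $W^u$. The following facts also hold for stable manifolds, with $f$ replaced by $f^{-1}$.

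**(F1)** (Pesin theory; see [BP].) There are $\lambda>0$ and compact sets of regular points, of measure arbitrarily close to $1$, on each of which the following hold. The splitting $E^s\oplus E^c\oplus E^u$ is continuous. The local unstable discs have uniform size, are tangent to $E^u$ at their centres, and vary continuously in the $C^1$ topology. For $z$ in the disc at $x$ and $j\ge0$, we have $d^u(f^{-j}x,f^{-j}z)\le Ce^{-\lambda j}$.

**(F2)** ([LS], [LY].) There is a measurable partition $\xi^u$ subordinate to $W^u$ such that the leafwise diameter of $f^{-j}(\xi^u(x))$ tends to zero a.e. Here *subordinate* means that $\xi^u(x)$ is a neighbourhood of $x$ in $W^u(x)$ for a.e. $x$. Given $\rho_0>0$, we can replace $\xi^u$ by $f^{-j}\xi^u$ to ensure that $\xi^u(x)\subset B^u(x,\rho_0)$ outside a set of arbitrarily small measure.

**(F3)** ([LY].) Let $\mu_x^u$ be the conditional measures of a subordinate partition, and put
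$$V^u(x,m,\rho)=\{z\in W^u(x):d^u(f^jx,f^jz)<\rho\text{ for }0\le j\le m\}.$$
Then, almost everywhere,
$$\lim_{r\to0}\frac{\log\mu_x^u(B^u(x,r))}{\log r}=\delta^u,\qquad \lim_{\rho\to0}\liminf_{m\to\infty}\frac{-\log\mu_x^u(V^u(x,m,\rho))}m=h.$$
Moreover, $h=0$ implies $\delta=0$, and in all cases $\overline d_\mu\le\delta+\dim E^c$ a.e.

Assume from now on that $\delta>0$. Then $h>0$, so $\mu$ is nonatomic, and $E^s$ and $E^u$ are nonzero by Ruelle's inequality. Enlarge $L$ so that it also bounds $\|Df^{-1}\|$ and $\|D\varphi_a\|$ for $|a|\le4$. Write $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$.

Choose a compact subset $\Lambda$ of one of the sets in (F1) that is a block for $f$ with $(E,F)=(E^{cs},E^u)$, and a block for $f^{-1}$ with $(E,F)=(E^{cu},E^s)$. This is done as in Proposition 4. By Oseledets' theorem, the required inequalities hold for all iterates $t\ge t_*$ on a set of positive measure, and we pass to a subset with return times at least $t_*$.

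**Lemma 8.** There are $\rho_0,C_0>0$ with the following property. Let $x,y\in\Lambda$, $x'\in B^u(x,\rho_0)$, $z\in M$, $|a|\le2$ and $0<r\le\rho_0$. Suppose that
$$d(\varphi_ax,y)\le r,\qquad d(\varphi_ax',z)\le r,$$
and that $v=\exp_y^{-1}z$ satisfies $\|v^u\|\le\|v^{cs}\|+r$. Then $d^u(x,x')\le C_0r$. The symmetric statement holds for stable manifolds.

*Proof.* Otherwise there is a sequence of such configurations with $\sigma_i=d^u(x_i,x_i')\to0$ and $r_i/\sigma_i\to0$. Pass to a subsequence along which $x_i\to x$, $a_i\to a$ and $y_i\to y=\varphi_ax$. Both $x$ and $y$ lie in $\Lambda$. By (F1), we may assume that $\sigma_i^{-1}\exp_{x_i}^{-1}x_i'$ converges to a unit vector $w\in E^u(x)$. Then $v_i/\sigma_i\to D\varphi_aw\ne0$.

The space $E^u$ consists of the vectors that are exponentially contracted in backward time, and $\varphi_a$ commutes with $f$. Hence $D\varphi_aw\in E^u(y)$. Divide the inequality $\|v_i^u\|\le\|v_i^{cs}\|+r_i$ by $\sigma_i$. Continuity of the splitting on $\Lambda$ gives $\|D\varphi_aw\|\le0$, a contradiction. ∎

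Shrink $\rho_0$ so that, for $x\in\Lambda$, the balls $B^u(x,\rho_0)$ and $B^s(x,\rho_0)$ lie in the local discs, and $d^s(x,z)\le2d(x,z)$ for $z\in B^s(x,\rho_0)$. Fix an integer $A\ge\max\{3/\mu(\Lambda),2/\lambda\}$, and write
$$N=An,\qquad r=e^{-n}.$$
None of these choices depends on the number $\varepsilon$ introduced next.

### Proof of Proposition 7

**Step 1: a good set.** Fix $0<\varepsilon<\delta/(13A)$. By (F2) and (F3), we can choose $\xi^u$, $\xi^s$, a number $\rho\in(0,\rho_0)$ and a set $G\subset\Lambda$ of positive measure such that, for $x\in G$ and $*\in\{s,u\}$:

* **(G1)** $\xi^*(x)\subset B^*(x,\rho_0)$.
* **(G2)** $\mu_x^*(B^*(x,\sigma))\le C\sigma^{\delta^*-\varepsilon}$ for $0<\sigma\le1$.
* **(G3)** $\mu_x^s(V^s(x,m,\rho))\le Ce^{-(h-\varepsilon)m}$ for $m\ge0$.

Next choose $b$ large enough for Lemma 3, for both $f$ and $f^{-1}$, and so that $2L^te^{-bt}<\rho$ for all $t\ge1$. Let $\mathcal P=\mathcal P(\Lambda,b)$. Since $h_{\mathcal P}\le h$, the Shannon–McMillan–Breiman theorem and Lemma 2 allow us to shrink $G$, keeping its measure positive, so that for some $n_0$:

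* **(G4)** For every $m\ge0$, each of $\mathcal P_0^m$ and $\mathcal P_{-m}^0$ has at most $Ce^{(h+\varepsilon)m}$ atoms meeting $G$.
* **(G5)** For $x\in G$ and $n\ge n_0$, the orbit of $x$ visits $\Lambda$ at least $2n$ times in each of $[1,N]$ and $[-N,-1]$. Moreover, $e^{-b\ell(f^jx)}\ge e^{-\varepsilon n}$ at every visit with $|j|\le N$.

We claim that
$$\mu_w^s(\mathcal P_{-m}^0(w))\le Ce^{-(h-\varepsilon)m}\qquad(w\in G,\ m\ge0).\tag{5}$$
Let $z\in\xi^s(w)\cap\mathcal P_{-m}^0(w)$. Suppose that $0\le j\le m$, that $f^{-j}w\in\Lambda$, and that $d^s(f^{-j}w,f^{-j}z)<\rho_0$. The two points lie in the same atom of $\mathcal P$, so this distance is at most $2e^{-bt}$, where $t=\ell(f^{-j}w)$. It therefore stays below $\rho$ for the next $t$ backward iterates, and these include the next backward visit to $\Lambda$. Induction from $j=0$, using (G1), gives $z\in V^s(w,m,\rho)$. Now (G3) proves (5).

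**Step 2: few itineraries occur near a typical point.** For $x\in G$, let
$$Y_n(x)=\{y\in G:d(\varphi_ax,y)<3Lr\text{ for some }|a|\le2\}.$$
Let $U_n(x)$ and $S_n(x)$ be the numbers of atoms of $\mathcal P_0^N$ and of $\mathcal P_{-N}^0$, respectively, that meet $Y_n(x)$.

Divide $[-2,2]$ into at most $Ce^{\varepsilon n}$ intervals $I$, so short that $d(\varphi_az,z)\le e^{-\varepsilon n}$ for all $z\in M$ and $|a|\le|I|$. For an atom $Q$ of $\mathcal P_0^N$, put
$$Z(Q,I)=\{x\in G:d(\varphi_ax,y)<3Lr\text{ for some }a\in I,\ y\in Q\cap G\}.$$
This set is relatively open in $G$, hence measurable.

Suppose that $x,x'\in Z(Q,I)$ lie in the same atom of $\xi^u$, with witnesses $(a,y)$ and $(a',y')$. Put $z=\varphi_{a-a'}y'$. Then $d(\varphi_ax',z)\le3L^2r$. Whenever $0\le j\le N$ and $f^jy\in\Lambda$, property (G5) gives
$$d(f^jy,f^jz)\le d(f^jy,f^jy')+e^{-\varepsilon n}\le2e^{-b\ell(f^jy)}.$$
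By Lemma 3(i) with $p=2n$, the vector $v=\exp_y^{-1}z$ satisfies $\|v^u\|\le\|v^{cs}\|+r$. For large $n$, Lemma 8 then gives $d^u(x,x')\le3C_0L^2r$.

By (G2), the set $Z(Q,I)$ therefore has conditional measure at most $Cr^{\delta^u-\varepsilon}$ on every atom of $\xi^u$. Summing over $Q$ and $I$, and using (G4), we get
$$\int_GU_n\,d\mu\le\sum_{Q,I}\mu(Z(Q,I))\le Ce^{(h+\varepsilon)N-\delta^un+2\varepsilon n}.$$
The same argument for $f^{-1}$ bounds $\int_GS_n\,d\mu$, with $\delta^s$ in place of $\delta^u$. By Markov's inequality and Borel–Cantelli, a.e. $x\in G$ belongs, for all large $n$, to
$$G_n=\{x\in G:U_n(x)S_n(x)\le e^{2(h+\varepsilon)N-\delta n+6\varepsilon n}\}.$$

**Step 3: the probability of a return.** For $N\le m\le2N$ and $k\ge3N$, let
$$X_{n,m,k}=\{x\in G_n:f^mx\in G,\ \Delta_k(x)<r\}.$$
Fix an atom $\eta$ of $f^{-m}\xi^s$ that meets this set, and fix $x\in\eta\cap X_{n,m,k}$. Let $x'$ be any point of the same intersection. By (G1) and (F1), for large $n$,
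$$d(f^kx,f^kx')\le Ce^{-\lambda(k-m)}\le Ce^{-2n}\le r.$$
Let $a,a'\in[-1,1]$ realise $\Delta_k(x)$ and $\Delta_k(x')$. Then
$$d(\varphi_{a'-a}x,x')\le d(\varphi_{a'-a}x,\varphi_{a'}f^kx)+d(\varphi_{a'}f^kx,\varphi_{a'}f^kx')+d(\varphi_{a'}f^kx',x')<3Lr.$$
Thus $x'\in Y_n(x)$.

Since $f^mx'\in G$, property (G4) leaves at most $Ce^{(h+\varepsilon)(m-N)}$ possibilities for the itinerary of $x'$ between times $N$ and $m$. The number of atoms of $\mathcal P_{-N}^m$ meeting $\eta\cap X_{n,m,k}$ is therefore at most
$$CU_n(x)S_n(x)e^{(h+\varepsilon)(m-N)}\le Ce^{(h+\varepsilon)(N+m)-\delta n+6\varepsilon n}.$$

The map $f^m$ carries the conditional measure on $\eta$ to $\mu^s_{f^mx'}$. By (5) with $w=f^mx'$, each of these atoms has conditional measure at most $Ce^{-(h-\varepsilon)(N+m)}$. Multiply the two bounds, use $N+m\le3An$, and integrate over $\eta$:
$$\mu(X_{n,m,k})\le Ce^{-(\delta-12A\varepsilon)n}.\tag{6}$$

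**Step 4: conclusion.** Put $\beta=\delta-13A\varepsilon>0$. The sum of (6) over all $n$, all $m\in[N,2N]$ and all $k\in[3N,e^{\beta n}]$ is finite. By Lemma 2, for a.e. $x\in G$ and large $n$ there is $m\in[N,2N]$ with $f^mx\in G$. Borel–Cantelli therefore gives, for a.e. $x\in G$ and large $n$,
$$\Delta_k(x)\ge e^{-n}\qquad\text{whenever }3An\le k\le e^{\beta n}.$$
For large $k$, the choice $n=\lceil(\log k)/\beta\rceil$ is admissible. It yields $\Delta_k(x)\ge e^{-1}k^{-1/\beta}$.

The limsup in Proposition 7 is $f$-invariant, because $L^{-1}\Delta_k\le\Delta_k\circ f\le L\Delta_k$. By ergodicity, it is at most $1/\beta$ almost everywhere. Let $\varepsilon\to0$. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** The upper bound follows from (1) and (F3). The lower bound is trivial if $\delta=0$. If $\delta>0$, then a.e. $x$ is nonperiodic, so $\tau_r(x)\to\infty$. Proposition 7, with the trivial flow, gives
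$$r>\Delta_{\tau_r(x)}(x)\ge\tau_r(x)^{-1/\delta-o(1)}.$$
Hence $\underline R\ge\delta$. ∎

**Proof of Theorem C.** The map $\varphi_\theta$ is ergodic for all but countably many $\theta$ [PS]. Fix such a $\theta\in(0,1]$, put $f=\varphi_\theta$, and let $\delta=\delta^s+\delta^u$ for this map. By (F3), $\overline d_\mu\le\delta+1$.

Almost every $x$ is neither fixed nor periodic, so $\tau_r(x)\to\infty$. Also, $d(\varphi_tx,x)\ge\Delta_{\lfloor t/\theta\rfloor}(x)$. As in Theorem B, we obtain $\underline R\ge\delta$.

It remains to prove the flow version of (1) (compare [R]). For integers $K\ge1$, let
$$M_K=\{x:d(\varphi_tx,x)\ge t/K\text{ for all }0\le t\le1\}.$$
These sets cover all points that are neither fixed nor periodic. For $r=e^{-n}$ and $D\in\mathcal D_n$, put
$$t_D=\max\{1,n^2r/\mu(D)\},\qquad X_D=\{x\in D\cap M_K:\tau_r(x)>t_D\}.$$

Suppose that $\varphi_{ir}X_D$ meets $\varphi_{jr}X_D$, where $0\le i<j\le t_D/r$. Then some $x\in X_D$ satisfies $d(\varphi_{(j-i)r}x,x)<r$. Since $\tau_r(x)>t_D$, we have $(j-i)r<1$. Since $x\in M_K$, it follows that $j-i<K$.

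These translates of $X_D$ therefore have overlap at most $K$. By invariance of $\mu$,
$$\mu(X_D)\le Kr/t_D\le K\mu(D)n^{-2}.$$
Sum over $D$ and apply Borel–Cantelli, for each $K$. Since $\tau_r\to\infty$, Lemma 1 gives, for a.e. $x$ and large $n$,
$$\tau_{e^{-n}}(x)\le\frac{n^2e^{-n}}{\mu(\mathcal D_n(x))}\le\frac{n^4e^{-n}}{\mu(B(x,e^{-n}))}.$$
Thus $\underline R\le\underline d_\mu-1$ and $\overline R\le\overline d_\mu-1$. Together with $\delta\le\underline R$ and $\overline d_\mu\le\delta+1$, this gives
$$\underline R=\overline R=\delta,\qquad\underline d_\mu=\overline d_\mu=\delta+1\qquad\text{a.e.}$$
An almost everywhere constant pointwise dimension equals $\dim_H\mu$ [Y]. This completes the proof. ∎

## 7. Sharpness

Let $g$ be a hyperbolic automorphism of $\mathbb T^2$. In each example below, $\delta^s+\delta^u=2$, and products carry the maximum metric.

**The lower bound in Theorem B is attained.** Take $g\times\mathrm{id}$ on $\mathbb T^2\times\mathbb T^c$, with Lebesgue measure times a point mass. The Corollary, applied to $g$, gives $\underline R=\overline R=2$.

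**The upper bound is attained.** Take the product of $g$ with an ergodic rotation of $\mathbb T^c$ by a badly approximable vector $\theta$, with Lebesgue measure. Thus $\|k\theta\|\ge\kappa k^{-1/c}$ for some $\kappa>0$. At most $CKr^c$ integers $k\in[1,K]$ satisfy $\|k\theta\|<r$. For each of them, $\{x:d(g^kx,x)<r\}$ has measure at most $Cr^2$, because $g^k-\mathrm{id}$ preserves Lebesgue measure. Hence $\mu\{\tau_r\le K\}\le CKr^{2+c}$. Borel–Cantelli and (1) give $\underline R=\overline R=2+c$.

**Hyperbolicity cannot be dropped from Theorem A.** In the previous example, take $c=1$ and let $\theta$ be a Liouville number instead. Along a sequence of $n$, there are integers $q=e^{o(n)}$ with $\|q\theta\|<e^{-4n}$. Apply Kac's lemma for $g^q$ to the $O(e^{2n})$ cells of $\mathcal D_n$ in $\mathbb T^2$. Outside a set of measure $O(n^{-2})$, some $1\le j\le n^2e^{2n}$ satisfies $d(g^{qj}x,x)<e^{-n}$. For large $n$, also $\|qj\theta\|<e^{-n}$. Together with Theorem B, this gives $\underline R=2$, whereas $\dim_H\mu=3$.

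## References

[BK] M. Brin, A. Katok, *On local entropy*, Lecture Notes in Math. 1007 (1983), 30–38.

[Bo] M. Boshernitzan, *Quantitative recurrence results*, Invent. Math. 113 (1993).

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge Univ. Press, 2007.

[BPS] L. Barreira, Ya. Pesin, J. Schmeling, *Dimension and product structure of hyperbolic measures*, Ann. of Math. 149 (1999), 755–783.

[BR] S. Ben Ovadia, F. Rodriguez Hertz, *Neutralized local entropy and dimension bounds for invariant measures*, arXiv:2302.10874.

[BS] L. Barreira, B. Saussol, *Hausdorff dimension of measures via Poincaré recurrence*, Comm. Math. Phys. 219 (2001), 443–463.

[FLQ] G. Froyland, S. Lloyd, A. Quas, *Coherent structures and isolated spectrum for Perron–Frobenius cocycles*, Ergodic Theory Dynam. Systems 30 (2010).

[GP] S. Galatolo, M. J. Pacifico, *Lorenz like flows: exponential decay of correlations for the Poincaré map, logarithm law, quantitative recurrence*, arXiv:0901.0574.

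[K] I. Kontoyiannis, *Asymptotic recurrence and waiting times for stationary processes*, J. Theoret. Probab. 11 (1998).

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms, I and II*, Ann. of Math. 122 (1985), 509–574.

[M] R. Mañé, *A proof of Pesin's formula*, Ergodic Theory Dynam. Systems 1 (1981).

[OT] K. Oliveira, X. Tian, *Non-uniform hyperbolicity and non-uniform specification*, Trans. Amer. Math. Soc. 365 (2013).

[OW] D. Ornstein, B. Weiss, *Entropy and data compression schemes*, IEEE Trans. Inform. Theory 39 (1993), 78–83.

[PS] C. Pugh, M. Shub, *Ergodic elements of ergodic actions*, Compositio Math. 23 (1971).

[R] J. Rousseau, *Recurrence rates for observations of flows*, arXiv:1101.5332.

[S] B. Saussol, *Recurrence rate in rapidly mixing dynamical systems*, Discrete Contin. Dyn. Syst. 15 (2006); arXiv:math/0412211.

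[STV] B. Saussol, S. Troubetzkoy, S. Vaienti, *Recurrence, dimensions and Lyapunov exponents*, J. Stat. Phys. 106 (2002); arXiv:math/0109197.

[V] P. Varandas, *Entropy and Poincaré recurrence from a geometrical viewpoint*, Nonlinearity 22 (2009); arXiv:0809.2938.

[Y] L.-S. Young, *Dimension, entropy and Lyapunov exponents*, Ergodic Theory Dynam. Systems 2 (1982).
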